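\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\X}{\mathscr X}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Vc}{\mathcal V}
\newcommand{\G}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title[The hyperbolic $\Phi^4_3$-model in infinite volume]{Invariant Gibbs measures for the three-dimensional cubic wave equation in infinite volume}
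\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global dynamics for the defocusing cubic wave equation on $\R^3$ with data distributed according to an infinite-volume $\Phi^4_3$-measure, and we prove that the measure is invariant. The result holds for every coupling constant, every mass, and every infinite-volume limit of the periodic measures. The dynamics form a flow and propagate with speed at most one. Previously, invariance was known on the torus, by work of Bringmann, Deng, Nahmod, and Yue.

The proof does not use the periodic theory. It combines two ingredients: a subpolynomial bound for the linearization of the regularized flow, obtained by dominating wave diagrams by Euclidean ones, and a comparison principle for flows whose Gibbs measures are related by an almost symplectic map.
\end{abstract}

\maketitle
\tableofcontents

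\section{Introduction}

Let $\lambda>0$ and $a\in\R$. The subject of this article is the formal Hamiltonian
\[
H(u,p)=\int_{\R^3}\Big(\frac{p^2}{2}+\frac{|\nabla u|^2}{2}+\frac{\lambda u^4}{4}+(a-\infty)\frac{u^2}{2}\Big)\,dx,
\]
in which $\infty$ stands for a divergent counterterm. With $\Box=\partial_t^2-\Delta$ and $p=\partial_tu$, its equation of motion is
\begin{equation}\label{eq:NLW}
\Box u+\lambda u^3+(a-\infty)u=0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
The formal Gibbs measure $e^{-H}du\,dp$ is the product of a $\Phi^4_3$-measure in $u$ and white noise in $p$. Informally, our result reads as follows. The precise statement is Theorem \ref{thm:main}.

\begin{theorem}[Infinite-volume dynamics, formal version]
For every infinite-volume limit $\mu$ of the periodic Gibbs measures, equation \eqref{eq:NLW} defines a global flow on $\mu$-almost all data. This flow preserves $\mu$ and has finite speed of propagation.
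\end{theorem}

\subsection{Earlier results}

\subsubsection{The measure}
The $\Phi^4_3$-measure was constructed in finite volume by Glimm and Jaffe \cite{GJ73}, and in infinite volume at weak coupling by Feldman and Osterwalder \cite{FO76}. More recent constructions include \cite{BG20,GH21}. Uniqueness of the infinite-volume measure is a high-temperature phenomenon \cite{DHYZ}, and we shall not need it.

\subsubsection{Periodic dynamics}
The use of Gibbs measures to obtain global solutions goes back to Bourgain \cite{B94,B96}. For the wave equation on $\T^2$ see \cite{OT20}, and for Hartree nonlinearities on $\T^3$ see \cite{Br24}. The closest earlier work is that of Bringmann, Deng, Nahmod, and Yue \cite{BDNY}. They proved that the solutions of \eqref{eq:NLW} on $\T^3$ with sharp frequency truncation converge almost surely, and that the limit preserves the Gibbs measure. In the comments on their theorem, they leave open the extension to $\R^3$ and the flow property. Liu \cite{Liu} recently proved weak universality on $\T^3$ for models with stronger dispersion.

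\subsubsection{Infinite volume}
For Schr\"odinger equations on the line, see \cite{B00,BS}. For wave equations on $\R^2$, invariance was proved by Oh, Tolomeo, Wang, and Zheng \cite{OTWZ} (with damping and noise) and by Barashkov and Laarne \cite{BL}. The latter authors ask about $\R^3$. In two dimensions the local theory is manifestly local in space, which permits a reduction to the torus. The theory of \cite{BDNY} is built on sharp Fourier projections and does not give such a reduction directly.

\subsection{Setting and main result}
Fix a smooth radial $\rho\geq0$, supported in the unit ball, with $\int\rho=1$. Put $\rho_N=N^3\rho(N\cdot)$ and
\[
M_N=a-3\lambda c_\rho N+\frac{3\lambda^2}{8\pi^2}\log N,\qquad c_\rho=\iint\frac{\rho(x)\rho(y)}{4\pi|x-y|}\,dx\,dy .
\]
These are the usual Wick and logarithmic counterterms. On $\T_L=(\R/L\mathbb Z)^3$ consider
\begin{equation}\label{eq:reg}
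\Box u+\rho_N*\big(\lambda(\rho_N*u)^3+M_N\,\rho_N*u\big)=0 .
\end{equation}
After subtracting the free wave, the energy method gives a global flow $\Phi^{N,L}_t$ on pairs $\phi=(u,p)$. It preserves the probability measure
\[
d\mu_{N,L}\propto\exp\Big(-\int_{\T_L}\frac\lambda4(\rho_N*u)^4+\frac{M_N}{2}(\rho_N*u)^2\Big)\,d\mathfrak g(u)\,d\mathfrak w(p).
\]
Here $\mathfrak w$ is white noise, and $\mathfrak g$ is the massless free field with Lebesgue measure on the zero mode. Fix $0<\epsilon<1/10$. We regard periodic fields as elements of
\[
\X=H^{-1/2-\epsilon}_{\rm loc}(\R^3)\times H^{-3/2-\epsilon}_{\rm loc}(\R^3).
\]
A sequence $(N_k,L_k)$ is \emph{admissible} if $N_k\to\infty$ and $20\le L_k\le(\log N_k)^2$. A \emph{Gibbs state} is a weak limit of $\mu_{N_k,L_k}$ along an admissible sequence. The lower bound on $L_k$ is a normalization, since scaling changes $L$ at the price of changing $\lambda$ and $a$.

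\begin{theorem}[Infinite-volume dynamics, rigorous version]\label{thm:main}
Let $\lambda>0$ and $a\in\R$. Along every admissible sequence, the measures $\mu_{N_k,L_k}$ are tight on $\X$. For fixed $L\geq20$ they converge to a measure $\mu_L$. The family $(\mu_L)$ is tight, and its limit points as $L\to\infty$ are Gibbs states.

Moreover, there is one Borel map $\Phi\colon\X\to C(\R;\X)$ with the following properties for every Gibbs state $\mu$.
\begin{enumerate}
\item[(i)] (Convergence) Let $(N_k,L_k)$ be admissible, and let random data $\phi_k\sim\mu_{N_k,L_k}$ converge in probability to $\phi\sim\mu$. Then $\Phi^{N_k,L_k}\phi_k\to\Phi\phi$ in probability in $C(\R;\X)$.
\item[(ii)] (Invariance) $(\Phi_t)_\#\mu=\mu$ for all $t\in\R$.
\item[(iii)] (Flow property) For each $s$, $\mu$-almost surely, $\Phi_0\phi=\phi$ and $\Phi_{t+s}\phi=\Phi_t\Phi_s\phi$ for all $t$.
\item[(iv)] (Finite speed) For open $O\subseteq\R^3$ and $\delta>0$, the restriction of $\Phi_t\phi$ to $O$ is $\mu$-almost surely a measurable function of the restriction of $\phi$ to $\{\dist(\cdot,O)<|t|+\delta\}$.
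\end{enumerate}
\end{theorem}

Two comments are in order.
\begin{enumerate}
\item There is no smallness or uniqueness assumption. The same map $\Phi$ serves all tori and all infinite-volume states. Couplings as in (i) exist by Skorokhod's theorem.
\item Theorem \ref{thm:main} does not literally contain the theorem of \cite{BDNY}. We mollify instead of projecting, and each regularized flow starts from its own Gibbs measure rather than from the limiting one. For the dynamics of \cite{BDNY} itself, we prove the flow property in Appendix \ref{app}.
\end{enumerate}

\subsection{Main ideas}

\subsubsection{Logarithmic losses}
We show that, outside a small set, the linearization of the flow with cutoff $N$ has norm $N^{o(1)}$ on $H^{1/2}\times H^{-1/2}$. We use time steps of length $(\log N)^{-4/5}$, lose a power of $\log N$ in each, and restart by invariance. On such short steps the logarithmic counterterm is perturbative, so no para-controlled Ansatz is required. Playing a Gronwall loss against a polynomial gain is the strategy of Yudovich \cite{Y63} and of \cite{B00,BS}.

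\subsubsection{Euclidean domination}
The retarded wave kernel is a measure on the light cone whose time integral is $1/(4\pi|x|)$. The covariance of a free wave is also $O(1/|x|)$. Hence every wave diagram is bounded by a diagram of the Euclidean $\Phi^4_3$-theory, and power counting in the spirit of \cite{W60} treats all orders at once. Operator norms are estimated through traces of high powers, as in \cite{DNY}.

\subsubsection{Representation of the measure}
As in \cite{BDNY}, stochastic quantization couples the Gibbs measure to a Gaussian. We first condition on a noisy observation of the field, a device related to \cite{BD}. This makes the low frequencies deterministic. The remainder is controlled by a weighted energy estimate in the style of \cite{GH21}.

\subsubsection{Comparison of flows}
The generator $\mathcal L$ of a Gibbs dynamics satisfies the classical KMS identity $\E[h\,\mathcal Lg]=\E\{g,h\}$; see \cite{AS,FKV}. The dynamics is therefore determined by the measure and the Poisson bracket. A first-order version of Polchinski's flow \cite{P84}, used as a transport map as in \cite{Sh}, approximately carries one regularized measure to the next. It changes the bracket by $O(N^{-1/4})$, which beats the loss $N^{o(1)}$. A duality argument of the type in \cite{DL} then shows that the two flows are close. The only cancellation needed is static and of second order.

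\subsection{Open problems}
We do not prove that $\Phi$ agrees on the torus with the limit of the sharply truncated flows. Nor do we prove that \eqref{eq:reg} converges when started from the limiting measure. Global existence for free field data, which are singular with respect to the Gibbs measure, is not addressed.

\subsection{Overview of the paper}
Section \ref{sec:prelim} introduces an auxiliary model. Section \ref{sec:compare} states three main estimates and uses them to compare flows, and Section \ref{sec:global} deduces Theorem \ref{thm:main}. Sections \ref{sec:diagrams} and \ref{sec:rep} treat diagrams and the Gibbs measure. The main estimates are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Parameters}
We write $N=e^\ell$ and $\T=\T_L$, where $L\geq20$ is arbitrary. The letter $A$ denotes an arbitrarily large number. An event is \emph{$m$-certain} if its complement has probability at most $m^{-A}$. Every statement is proved for all $A$, so we apply earlier statements with larger values of $A$ without comment.

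The order $n$ of our Picard expansions is large depending on $A$, and $\ell$ is large depending on $\lambda,a,\rho,\epsilon,A,n$. Implicit constants, and exponents written $O(1)$, may depend on these parameters. An exponent $C$ in $m^C$ or $N^C$ does not depend on $A$ or $n$. \emph{No constant depends on $L$.}

We write $|x|$ for the distance to $0$ in $\T$, and put $B_R=\{|x|<R\}$ and $\BB_j=B_{\ell^2+10j\ell}$.

\subsection{The auxiliary model}
Fix a smooth convex $b$ with $b=0$ on $(-\infty,0]$ and $b'=1$ on $[1,\infty)$. Define
\[
\theta_\ell(x)=\ell+b(|x|^{1/2}-\ell),\qquad N(x)=e^{\theta_\ell(x)},\qquad \Rc u(x)=(\rho_{N(x)}*u)(x).
\]
Then $\theta_\ell\ge\ell$ is $1$-Lipschitz, $N(x)=N$ on $B_{\ell^2}$, and $N(x)\sim N$ on $\BB_4$. The derivative $\dot\theta=\partial_\ell\theta_\ell$ is Lipschitz, equals $1$ on $B_{\ell^2}$, and vanishes outside $B_{(\ell+1)^2}$. Thus varying $\ell$ changes the cutoff only in a region of volume $O(\ell^6)$.

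We also flatten the quartic at amplitudes that the field does not reach. Fix a smooth even $\Vc$ such that $\Vc(s)=s^4/4$ on $[-1,1]$, $3\le\Vc''(s)\le3s^2$ for $|s|\ge1$, and $\Vc''$ is constant for large $|s|$. Put
\[
\Vc_x(s)=N(x)^{5/2}\Vc(N(x)^{-5/8}s),\qquad f(s)=\lambda\Vc_x'(s)+M_{N(x)}s,\qquad P(s)=\lambda s^3+M_{N(x)}s .
\]
Then $f(s)=P(s)$ for $|s|\le N^{5/8}$, while $|f'|\lesssim N(x)^{5/4}$ and $|f''|\lesssim N(x)^{5/8}$ everywhere. Let
\[
U(u)=\int\lambda\Vc_x(\Rc u)+\tfrac12M_{N(x)}(\Rc u)^2,\qquad d\nu_\ell\propto e^{-U}d\mathfrak g,\qquad\mu_\ell=\nu_\ell\otimes\mathfrak w .
\]
The equation $\Box u+\Rc^*f(\Rc u)=0$ has a globally Lipschitz, smoothing nonlinearity. Its flow $\Phi^\ell_t$ preserves $\mu_\ell$, by the usual Galerkin argument. From now on, $H$ denotes its Hamiltonian.

\subsection{Localized flows}
Let $\Hc=H^{1/2}\times H^{-1/2}$, let $\Hc(O)$ be the restriction space, and write $w[t]=(w,\partial_tw)(t)$. The following argument is of the kind used for anharmonic lattices \cite{LLL}.

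\begin{lemma}[Approximate finite speed]\label{lem:speed}
Let $|t|\le1$ and $|V|\lesssim N^{5/4}$. Suppose that $\Box w+\rho_N*(V\rho_N*w)=\rho_N*F$ and $w[0]=0$. Then
\[
\|w[t]\|_\Hc\lesssim e^{O(|t|N^{5/8})}\|F\|_{L^1_tL^2_x}.
\]
If $F(s,y)=0$ whenever $\dist(y,O)\le|t-s|+N^{-1/16}$, then $\|w[t]\|_{\Hc(O)}\le e^{-N^{7/8}}\|F\|_{L^1_tL^2_x}$.
\end{lemma}

\begin{proof}
The $k$-th term of the Neumann series has norm at most a constant times $O(t^2N^{5/4})^k\|F\|_{L^1L^2}/(2k)!$. Its support exceeds the light cone of $\supp F$ by at most $(2k+1)/N$. In the second case, only terms with $k\ge N^{15/16}/3$ reach $O$.
\end{proof}

The lemma applies to differences of nonlinear solutions, with $V$ a difference quotient of $f$. Nonzero data are handled by subtracting a free wave.

For $R\le\ell$, let $S^R_t$ be the flow of
\begin{equation}\label{eq:loc}
\Box u+\rho_N*\big(\one_{B_R}f(\rho_N*u)\big)=0 ,
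\end{equation}
and write $S_t$ when $R=\ell$. For $2\le j\le\ell/2$ define the increasing seminorms
\[
\|w\|_j=\|w\|_{\Hc(B_j)}+\varepsilon_j\|w\|_{\Hc(B_{\ell+j})},\qquad\varepsilon_j=\exp\big(-(\ell-j)N^{2/3}\big).
\]
Since $e^{O(N^{5/8})}\varepsilon_j\le\varepsilon_{j+2}$ and $N^2e^{-N^{7/8}}\le\varepsilon_j$, Lemma \ref{lem:speed} gives, for $|t|\le1$,
\begin{align}
\|S_t\phi-S_t\phi'\|_j&\le e^{O(N^{5/8})}\|\phi-\phi'\|_{j+2},\label{eq:crude}\\
\|S_t\phi-\Phi^\ell_t\phi\|_j&\le e^{-\ell N^{2/3}/3}\,\|f(\Rc u)\|_{L^1([0,t];L^2(B_{2\ell}))}.\label{eq:locerror}
\end{align}
In \eqref{eq:locerror}, $u$ is the solution given by $\Phi^\ell$. For $|t|\le N^{-2}$, the factor in \eqref{eq:crude} is $O(1)$.

\subsection{The Poisson bracket}
Call a bounded Borel function $g$ \emph{regular} if $|g(\phi+w)-g(\phi)|\le\Lip(g)\|w\|_\Hc$ for all $\phi$ and all $w\in\Hc$. The measure $\mu_\ell$ is equivalent to a Gaussian measure with Cameron--Martin space $H^1\times L^2$. Hence a regular $g$ is almost everywhere differentiable in these directions \cite[Section 5.11]{Bog}, and $\|\nabla g\|_{\Hc^*}\le\Lip(g)$. The bracket
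\[
\{g,h\}=\la\nabla_ug,\nabla_ph\ra-\la\nabla_pg,\nabla_uh\ra
\]
therefore satisfies $|\{g,h\}|\lesssim\Lip(g)\Lip(h)$.

Let $h$ be a smooth cylinder function with bounded derivatives, and let $\mathcal Lh=\la p,\nabla_uh\ra-\la\nabla_uH,\nabla_ph\ra$. Invariance and Gaussian integration by parts give
\begin{equation}\label{eq:KMS}
\frac{d}{ds}\Big|_{s=0}\E[h\cdot g\circ\Phi^\ell_s]=-\E[g\,\mathcal Lh]=\E\{g,h\}.
\end{equation}
Every regular $h$ is a bounded almost everywhere limit of such cylinder functions, with gradients converging in the same sense in $\Hc^*$. To see this, take Gaussian conditional expectations on finitely many Fourier modes and mollify.

\section{Main estimates and comparison of flows}\label{sec:compare}

\subsection{Main estimates}
A \emph{test pair} is an element $e\in C_c^\infty(B_1)^2$ with $\|e\|_{C^2}\le1$.

\begin{proposition}[Static estimates]\label{prop:static}
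For all unit balls $B\subseteq\BB_1$, all $q<\infty$, and all test pairs $e$,
\begin{gather*}
\big\|\|\phi\|_{\X(B)}\big\|_{L^q(\mu_\ell)}\lesssim_q\ell^2,\qquad
\|\partial_t\la\Phi^\ell_t\phi,e\ra\|_{L^2(\mu_\ell)}\lesssim\ell,\\
\mu_\ell\big(\|\Rc u\|_{L^\infty(\BB_1)}>\tfrac12N^{5/8}\big)\le N^{-A}.
\end{gather*}
\end{proposition}

Let $\varrho(x)=\int_{|x|}^\infty r\rho(r)\,dr$, and let $\Qc$ have kernel $\dot\theta(x)N(x)\varrho(N(x)(x-y))$. Since $-\Delta\varrho=\nabla\cdot(x\rho)$, we have $\partial_\ell\Rc=\Qc(-\Delta)$. Define
\[
v_\ell(u)=-\Qc^*f(\Rc u).
\]
Let $T_{\ell\to\ell'}$ be the flow of $\partial_\ell u=v_\ell(u)$. It leaves $p$ unchanged.

\begin{proposition}[Transport]\label{prop:transport}
Let $|\ell'-\ell|\le1$ and $T=T_{\ell\to\ell'}$. Then:
\begin{enumerate}
\item[(i)] $\|DT-1\|_{L^2\to H^{1/2}}\lesssim N^{-1/4}$ everywhere.
\item[(ii)] $\|Tu-u\|_{L^2}\le N^{-1/8}$ on an $N$-certain set.
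\item[(iii)] $\|T_\#\mu_\ell-\mu_{\ell'}\|_{\rm TV}\le N^{-1/10}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Linearized flow]\label{prop:step}
Let $\ell^{4/5}\le m\le N^{1/10}$ and $2\le j\le\ell/2-8$. There is a compact $m$-certain set $\mathcal G$ with the following property. If $\|\phi'-\phi\|_{j+8}\le m^{-C}$ for some $\phi\in\mathcal G$, then every solution $w$ of the linearized equation along $S_t\phi'$ satisfies
\[
\|w[t]\|_j\le m^C\|w[t']\|_{j+8}\qquad\text{for }|t|,|t'|\le1/m .
\]
\end{proposition}

It is important that $C$ does not depend on $A$.

\subsection{Approximate solutions of Liouville's equation}
Put $m_0=\ell^{4/5}$, $\tau=1/(2m_0)$, and $J=\lceil30\log\ell\rceil$. By \eqref{eq:locerror} and Proposition \ref{prop:static}, replacing $S_t$ by $\Phi^\ell_t$ inside an $N$-Lipschitz function of $\|\cdot\|_j$ costs at most $e^{-N^{1/2}}|t|$ in $L^1(\mu_\ell)$.

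We need a local cutoff to the good set that changes little along the flow. We obtain it by averaging in time. Each average is then controlled by a further cutoff on a shorter time scale.

\begin{lemma}[Cutoff]\label{lem:cutoff}
For $2\le j\le\ell/3$ there is a function $\chi$ with values in $[0,1]$ such that:
\begin{enumerate}
\item[(i)] $\chi$ is $N^{1/200}$-Lipschitz for $\|\cdot\|_{j+J}$.
\item[(ii)] $\E(1-\chi)\le\ell^{-A}$, and $\E|\chi\circ S_s-\chi|\le\ell^{-A}|s|$ for $|s|\le\tau$.
\item[(iii)] If $\chi(\phi)>0$ and $|t|\le\tau$, then $\|DS_t(\phi)w\|_j\le m_0^C\|w\|_{j+8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta>0$ be small in terms of $C$. Put $m_i=m_0^{2^i}$ for $0\le i\le I$, where $I$ is maximal with $m_I\le N^\delta$, and put $m_{I+1}=N^2$. Let $j_i=j+8i$, so that $j_{I+2}\le j+J$. Let $\mathcal G_i$ be the set from Proposition \ref{prop:step} for $(m_i,j_i)$. With distance measured in $\|\cdot\|_{j_{i+1}}$, define
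\[
\chi_i=\big(1-m_i^C\dist(\cdot,\mathcal G_i)\big)_+,\qquad
\bar\chi_i=2m_{i+1}\int_0^{1/(2m_{i+1})}\chi_i\circ S_{-r}\,dr,\qquad\chi=\prod_{i=0}^I\bar\chi_i .
\]
If $\bar\chi_i(\phi)>0$, then $\chi_i(S_{-r}\phi)>0$ for some $0\le r\le1/(2m_i)$. Hence
\[
\|DS_t(\phi)w\|_{j_i}\le m_i^C\|w\|_{j_{i+1}}\qquad\text{for }|t|\le1/(2m_i).
\]
The case $i=0$ is (iii). The case $i+1$ shows that, where $\bar\chi_{i+1}>0$, the derivative of $\bar\chi_i$ is at most $m_i^Cm_{i+1}^C$ with respect to $\|\cdot\|_{j_{i+2}}$. For $\bar\chi_I$ we use the short-time form of \eqref{eq:crude} instead. Along any segment in $\Hc$, all factors are Lipschitz by \eqref{eq:crude}. So the product rule gives (i).

Finally, for any $A'$, invariance gives $\E[(1-\chi_i)\circ S_r]\le2m_i^{-A'}$ for $|r|\le1$. Therefore
\[
\E(1-\bar\chi_i)\le2m_i^{-A'},\qquad\E|\bar\chi_i\circ S_s-\bar\chi_i|\le8m_{i+1}m_i^{-A'}|s|.
\]
Since $m_{i+1}\le m_i^{4/\delta}$, summation yields (ii).
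\end{proof}

\begin{proposition}[Regular approximate solutions]\label{prop:liouville}
Let $e$ be a test pair and $G=\arctan\la\cdot,e\ra$. There are regular functions $g_t$, $0\le t\le1$, with $|g_t|\le2$ and $\Lip(g_t),|\partial_tg_t|\le N^{1/100}$, such that
\[
\|g_t-G\circ\Phi^\ell_t\|_{L^1(\mu_\ell)}\le\ell^{-A},\qquad
\big|\E[h\,\partial_tg_t]-\E\{g_t,h\}\big|\le\ell^{-A}\|h\|_\infty
\]
for all regular $h$.
\end{proposition}

\begin{proof}
For $0\le k\le2m_0+1$, let $\chi^k$ be the cutoff of Lemma \ref{lem:cutoff} with $j=2+kJ$ and with exponent $A'=3A+10$. Put $G_0=G$ and
\[
\tilde g_t=\chi^k\cdot G_k\circ S_{t-k\tau}\quad(k\tau\le t<(k+1)\tau),\qquad G_{k+1}=\chi^k\cdot G_k\circ S_\tau .
\]
Let $\mathsf L_k$ be the Lipschitz constant of $G_k$ for $\|\cdot\|_{2+kJ}$. Parts (i) and (iii) of the lemma give $\mathsf L_{k+1}\le m_0^C\mathsf L_k+2N^{1/200}$, and the same bound holds for $\tilde g_t$ on the $k$-th step. Since $m_0\log m_0=o(\ell)$, we get $\Lip(\tilde g_t)\le N^{1/100}$.

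Within one step, $|\tilde g_{t+s}-\tilde g_t\circ S_s|\le2|\chi^k-\chi^k\circ S_s|$. The jump at $k\tau$ is at most $2(1-\chi^k)$. By part (ii) and invariance,
\begin{equation}\label{eq:consistent}
\|\tilde g_{t+s}-\tilde g_t\circ\Phi_s^\ell\|_{L^1}\lesssim\ell^{-A'}\big(s+\#\{k:t<k\tau\le t+s\}\big).
\end{equation}
In particular, $\|\tilde g_t-G\circ\Phi^\ell_t\|_{L^1}\lesssim\ell^{1-A'}$. Let $\eta=\ell^{-A-2}$. Subdivide $[t,t+\eta]$, and use \eqref{eq:consistent} and \eqref{eq:KMS} on each piece. In the limit of fine subdivisions,
\[
\Big|\E[h(\tilde g_{t+\eta}-\tilde g_t)]-\int_t^{t+\eta}\E\{\tilde g_s,h\}\,ds\Big|\lesssim\ell^{-A'}\|h\|_\infty .
\]
This holds for cylinder functions $h$, and then for regular $h$ by approximation. Now take $g_t=\eta^{-1}\int_t^{t+\eta}\tilde g_s\,ds$, and recall that $\|\partial_t(G\circ\Phi_t^\ell)\|_{L^2}\lesssim\ell$.
\end{proof}

\subsection{Comparison of neighboring cutoffs}

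\begin{proposition}[Comparison]\label{prop:compare}
Let $|\ell'-\ell|\le1$ and $T=T_{\ell\to\ell'}$. For every test pair $e$,
\[
\mu_\ell\Big(\sup_{|t|\le1}|\la\Phi^\ell_t\phi-\Phi^{\ell'}_tT\phi,e\ra|>\ell^{-2}\Big)\le\ell^{-2}.
\]
\end{proposition}

\begin{proof}
By time reversal, it suffices to treat $t\geq0$ with slightly better bounds. Let $g_t$ and $g'_t$ be given by Proposition \ref{prop:liouville} for $\ell$ and $\ell'$. We differentiate $\E_{\mu_\ell}[g_t\cdot g_t'\circ T]$.

In the term containing $\partial_tg_t'$, we pass from $T_\#\mu_\ell$ to $\mu_{\ell'}$, use the equation for $g'_t$ with $h=g_t\circ T^{-1}$, and pass back. Each change of measure costs $O(N^{-1/10+2/100})$. Thus
\[
\frac d{dt}\E_{\mu_\ell}[g_t\cdot g'_t\circ T]=\E_{\mu_\ell}\big[\{g_t,g'_t\circ T\}+\{g'_t,g_t\circ T^{-1}\}\circ T\big]+O(\ell^{-A}).
\]
Outside a set of measure $N^{-1/10}$, the function $g_t$ is differentiable at $\phi$ and $g_t'$ is differentiable at $T\phi$, so the chain rule applies. If $DT$ were the identity, the two brackets would cancel by antisymmetry. By Proposition \ref{prop:transport}(i), their sum is $O(N^{-1/4+2/100})$. Hence the derivative is $O(\ell^{-A})$.

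Since $\{g,g\}=0$, the derivatives of $\E_{\mu_\ell}[g_t^2]$ and $\E_{\mu_{\ell'}}[(g'_t)^2]$ are also $O(\ell^{-A})$. At $t=0$, we have $\E|G-G\circ T|^2\lesssim N^{-1/4}$ by Proposition \ref{prop:transport}(ii). Therefore
\[
\E_{\mu_\ell}|G\circ\Phi^\ell_t-G\circ\Phi^{\ell'}_t\circ T|^2\lesssim\ell^{-A}\qquad(0\le t\le1).
\]
By Propositions \ref{prop:static} and \ref{prop:transport}(iii), outside a set of measure $O(\ell^{-3})$, both $\la\Phi^\ell_t\phi,e\ra$ and $\la\Phi^{\ell'}_tT\phi,e\ra$ have norm at most $\ell^4$ in $H^1([0,1])$. There we can remove the arctangent at a cost of $O(\ell^8)$, and interpolate between $L^2_t$ and $H^1_t$. Taking $A$ large finishes the proof.
\end{proof}

\section{Global well-posedness and invariance}\label{sec:global}

Iterating Propositions \ref{prop:transport} and \ref{prop:compare} in unit steps gives, for $\ell\ge\ell_0$ and $T=T_{\ell\to\ell_0}$,
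\begin{gather}
\|T_\#\mu_\ell-\mu_{\ell_0}\|_{\rm TV}+\mu_\ell\big(\|Tu-u\|_{L^2}>e^{-\ell_0/9}\big)\lesssim e^{-\ell_0/10},\label{eq:chain1}\\
\mu_\ell\Big(\sup_{|t|\le1}|\la\Phi^\ell_t\phi-\Phi^{\ell_0}_tT\phi,e\ra|>2/\ell_0\Big)\lesssim1/\ell_0 .\label{eq:chain2}
\end{gather}
In this section we assume $L\le\ell^2$, but $\ell_0$ is not constrained by $L$. Then $N(x)\equiv N$ at level $\ell$, so $\mu_\ell$ and $\Phi^\ell$ are translation invariant.

The measure $\mu_{N,L}$ has density proportional to $e^{-D}$ with respect to $\mu_\ell$, where $D\ge0$ and $D=0$ if $\|\Rc u\|_\infty\le N^{5/8}$. By Proposition \ref{prop:static}, the two measures are $O(N^{-A})$-close in total variation. By invariance, a union bound over a time grid of mesh $N^{-3}$, and Gaussian bounds for $\partial_t\Rc u=\Rc p$, the two flows coincide on any bounded time interval with probability tending to one. It therefore suffices to work with $\mu_\ell$ and $\Phi^\ell$.

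\subsection{Tightness}

\begin{lemma}\label{lem:tight}
The laws of $\Phi^\ell\phi$ under $\mu_\ell$ are tight in $C(\R;\X)$, uniformly in large $\ell$ and $20\le L\le\ell^2$.
\end{lemma}

\begin{proof}
By stationarity and translation invariance, it suffices to consider $\zeta\Phi^\ell_t\phi$ for $|t|\le1$, where $\zeta\in C_c^\infty(B_1)$. Let $R$ be large. Use \eqref{eq:chain1} and Proposition \ref{prop:static} with $\ell_0=\min(\ell,R^{1/4})$. This gives
\begin{equation}\label{eq:tail}
\mu_\ell(\|\phi\|_{\X(B_1)}>R)\lesssim R^{-A}.
\end{equation}
Next use \eqref{eq:chain2} and Proposition \ref{prop:static} with $\ell_0=\min(\ell,R)$. Outside a set of measure $O(1/R)$,
\begin{equation}\label{eq:modulus}
|\la\Phi^\ell_t\phi-\Phi^\ell_{t'}\phi,e\ra|\lesssim R^{-1}+R^2|t-t'|^{1/2}\qquad(|t|,|t'|\le1).
\end{equation}
Thus each Fourier coefficient of $\zeta\Phi^\ell_t\phi$, computed on a cube of side $4$, is tight in $C([-1,1])$.

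Let $P_k$ be the dyadic projection to frequency $k$. Apply \eqref{eq:modulus} with $R=k^{10}$ to the $O(k^3)$ test pairs that determine $P_k(\zeta\,\cdot)$. Apply \eqref{eq:tail}, with $\epsilon/2$ in place of $\epsilon$ and $R=k^{\epsilon/4}$, on a time grid of mesh $k^{-60}$. Outside a set of measure $O(k^{-7})$ we obtain $\sup_t\|P_k(\zeta\Phi_t^\ell\phi)\|_\X\lesssim k^{-\epsilon/4}$. These bounds are summable in $k$.
\end{proof}

\subsection{Local approximation of the flow}

\begin{lemma}\label{lem:approx}
Let $e$ be a test pair, $0<t_*\le1$, and $0<\delta<1/4$. There is a continuous map $\Psi\colon\X\to C([-t_*,t_*])$, depending only on the restriction of $\phi$ to the $(t_*+4\delta)$-neighborhood of $\supp e$, such that for all large $\ell$ and all $20\le L\le\ell^2$,
\[
\mu_\ell\Big(\sup_{|t|\le t_*}|\la\Phi^\ell_t\phi,e\ra-\Psi(\phi)(t)|>\delta\Big)\le\delta .
\]
\end{lemma}

\begin{proof}
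Let $O_i$ be the $(t_*+i\delta)$-neighborhood of $\supp e$. Choose $N_0=e^{\ell_0}$ large. All approximations below hold outside sets whose measure tends to zero as $\ell_0\to\infty$. By \eqref{eq:chain2}, we may replace $\Phi^\ell_t$ by $\Phi^{\ell_0}_tT_{\ell\to\ell_0}$.

Let $\tilde S_t$ be the solution map of \eqref{eq:loc} at cutoff $N_0$, with $\one_{B_R}$ replaced by the indicator of the cone $\{\dist(x,\supp e)\le t_*-|t|+\delta\}$. By Lemma \ref{lem:speed}, Proposition \ref{prop:static}, and \eqref{eq:chain1}, we may replace $\Phi^{\ell_0}_t$ by $\tilde S_t$. The quantity $\la\tilde S_t\phi,e\ra$ depends only on $\phi|_{O_2}$. As a function of $u\in L^2(O_2)$, it is Lipschitz with constant $e^{O(N_0^{5/8})}$. So it suffices to approximate $T_{\ell\to\ell_0}u$ in $L^2(O_2)$ up to $O(e^{-N_0^{3/4}})$.

By Proposition \ref{prop:transport}(i), the maps $T_{\ell_1\to\ell_0}$ are uniformly Lipschitz in $L^2$. By \eqref{eq:chain1}, we may therefore replace $T_{\ell\to\ell_0}$ by $T_{\ell_1\to\ell_0}$, where $\ell_1=N_0$ and $\ell\ge\ell_1$.

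Let $\tilde T$ be the flow from $\ell_1$ to $\ell_0$ of the vector field $-\Qc^*(\one_{O_3}f(\Rc u))$. The difference $T_{\ell_1\to\ell_0}u-\tilde Tu$ solves a linear equation. Its generator has range at most $2/N_0$ and integrated norm at most one. Its forcing is $-\Qc^*(\one_{O_3^c}f)$, evaluated along $T$, and has integrated $L^2$-norm at most one by \eqref{eq:displace} below. Only terms of order $k\ge\delta N_0/3$ in the Neumann series reach $O_2$, and they are bounded by $1/k!$. This is the required accuracy.

Put $\Psi(\phi)(t)=\la\tilde S_t(\tilde Tu,p),e\ra$. This map involves only finite-range operators inside $O_4\subseteq B_3$, where $N(x)$ is constant and $\dot\theta=1$. Hence it does not depend on $L$. It is continuous on $\X$ because all nonlinear terms contain only mollified fields.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
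Tightness follows from Lemma \ref{lem:tight}. For fixed $L$, the measures are Cauchy in the Prokhorov metric by \eqref{eq:chain1}. The family $(\mu_L)$ is tight by Lemma \ref{lem:tight}, and its limit points are Gibbs states by a diagonal argument.

Choose a countable family of translates $e_i$ of test pairs that separates the points of $\X$. Let $\Psi_{i,k}$ be the corresponding translates of the maps in Lemma \ref{lem:approx}, with $t_*=1$ and $\delta=2^{-k-3}$. Define $\Phi\phi$ on $[-1,1]$ as the unique continuous path with
\[
\la\Phi_t\phi,e_i\ra=\lim_{k\to\infty}\Psi_{i,k}(\phi)(t)\quad\text{uniformly in $t$, for all }i,
\]
if such a path exists and starts at $\phi$. Otherwise let it be the constant path $\phi$. Extend $\Phi$ to $\R$ by composing with $\Phi_{\pm1}$. This map is Borel and does not refer to any state.

Suppose $\mu_{N_k,L_k}\to\mu$ along an admissible sequence. Let $\mathsf X$ be a limit in law of a subsequence of the solutions. It is stationary with marginal $\mu$. By the portmanteau theorem, the estimate of Lemma \ref{lem:approx} holds with $\mathsf X(t)$ and $\mathsf X(0)$ in place of $\Phi^\ell_t\phi$ and $\phi$. By Borel--Cantelli, $\mathsf X=\Phi\mathsf X(0)$ on $[-1,1]$ almost surely. By stationarity, $\mathsf X(s+\cdot)=\Phi\mathsf X(s)$ on $\R$ almost surely, for each $s$. This proves (ii) and (iii), and it identifies the limit.

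In the setting of (i), every limit in law of $(\phi,\Phi\phi,\Phi^{N_k,L_k}\phi_k)$ has equal second and third components. This gives convergence in probability. Finally, Lemma \ref{lem:approx} with $t_*=|t|$ and $\delta\to0$ gives (iv) for $|t|\le1$. The general case follows from (ii) and (iii).
\end{proof}

\section{Stochastic diagrams}\label{sec:diagrams}

In this section, $\ell^{2/3}\le m\le N^{1/10}$ and $\Lambda^2=m^2-\Delta$. We put
\[
K(x)=\frac{e^{-m|x|/4}}{|x|+1/N}.
\]

\subsection{Kernel estimates}
For a radial function $k$ on $\R^3$, d'Alembert's formula reads
\begin{equation}\label{eq:dalembert}
\cos(t|\nabla|)k(r)=\frac{(r+t)k(|r+t|)+(r-t)k(|r-t|)}{2r}.
\end{equation}
Let $|t|,|t'|\le1/m$. It follows that the kernels of
\[
\cos(t|\nabla|)\cos(t'|\nabla|)\Lambda^{-2}\qquad\text{and}\qquad\sin(t|\nabla|)\sin(t'|\nabla|)|\nabla|^{-2}
\]
are $O(e^{-m|x|}/|x|)$. After mollification in one variable at scale $\sim1/N$, they are $O(K)$. The mollified kernel of $\Lambda^{-2}$ has gradient $O(K^2)$.

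Let $\G$ be space-time convolution with $\eta(t)\one_{t>0}\,\rho_N*\rho_N*\sin(t|\nabla|)/|\nabla|$, where $\eta\in C_c^\infty$ equals $1$ on $[-1,1]$. Also let
\[
\Dc(t)=\beta(t)\cos(t|\nabla|)\,\Lambda^{-1}\la\nabla/N\ra^{-4},\qquad\hat\beta(\sigma)=\la\sigma\ra^{-1}\la\sigma/N^3\ra^{-1}.
\]
For $|t|\le1/m$, both kernels satisfy a bound of the form
\begin{equation}\label{eq:cone}
|\G(t,x)|,\ |\Dc(t,x)|\lesssim K(x)\,\varpi(|t|-|x|)
\end{equation}
with an even function $\varpi$. For $\G$ we can take $\varpi(s)=N\one_{|s|\le2/N}$, which has integral $O(1)$. For $\Dc$ we can take $\varpi(s)=\ell e^{-m|s|/4}/(|s|+1/N)$, which has integral $O(\ell^2)$. Indeed, $|\beta|\lesssim\ell$, and the kernel $k$ of $\Lambda^{-1}\la\nabla/N\ra^{-4}$ satisfies $|k^{(i)}(r)|\lesssim e^{-mr/2}(r+1/N)^{-2-i}$ for $i=0,1$. Insert this in \eqref{eq:dalembert}, using the mean value theorem when $r<1/N$. Periodization changes only the constants.

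Convolution with $\Dc$ is a positive operator on $L^2(\R\times\T)$. Define $X$ and its dual $X'$ by
\[
\|\psi\|_X=\|\Dc^{-1/2}\psi\|_{L^2},\qquad\|F\|_{X'}=\|\Dc^{1/2}F\|_{L^2}.
\]
This is a variant of Bourgain's space $X^{1/2,1/2}$. The symbol of $\G$ is at most a constant times $|\hat\rho(\xi/N)|^2\la|\sigma|-|\xi|\ra^{-1}\la|\sigma|+|\xi|\ra^{-1}$. Comparing symbols gives
\begin{equation}\label{eq:G}
\|\G\|_{X'\to X}\lesssim m,\qquad\|\eta\,\rho_N*w\|_X\lesssim m\|w[0]\|_\Hc\quad\text{if }\Box w=0 .
\end{equation}
Write $\psi\in X$ as a superposition of modulated free waves. Since $\int\hat\beta\lesssim\ell$, the $L^4$ Strichartz estimate gives, on the time interval $[0,1]$,
\begin{equation}\label{eq:strichartz}
\|\psi\|_{L^4_{t,x}}+\|\psi\|_{L^\infty_tL^2_x}+\|\la\nabla\ra^{1/2}\la\nabla/N\ra^2\psi\|_{L^2_{t,x}}\lesssim\ell\|\psi\|_X .
\end{equation}

\subsection{Power counting}
We use the matroid partition theorem of Edmonds and Fulkerson \cite{EF}. Let $r_1,\dots,r_k$ be rank functions of matroids on a finite set, and suppose $|\mathcal A|\le\sum_ir_i(\mathcal A)$ for every subset $\mathcal A$. Then the set is a disjoint union of sets $F_i$, with $F_i$ independent in the $i$-th matroid.

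Let $\Gamma$ be a connected multigraph without self-loops, with $V$ vertices and $E$ edges. Let $t(\Gamma)$ be the number of pairs of vertices joined by exactly three edges. Assign positions in $\T$ to the vertices, and write $x_e$ for the difference along the edge $e$. Let $\mathcal I(\Gamma)$ be the integral of $\prod_eK(x_e)$ over all positions but one.

\begin{lemma}[Power counting]\label{lem:graph}\
\begin{enumerate}
\item[(i)] If every nonempty vertex set $S$ spans at most $3(|S|-1)$ edges, then $\mathcal I(\Gamma)\lesssim m^{E-3(V-1)}\ell^V$.
\item[(ii)] Suppose that all degrees are at most $4$, and that $\Gamma$ is not a $4$-regular graph on two or three vertices. Then $\mathcal I(\Gamma)\lesssim m^{E-3(V-1)}\ell^{t(\Gamma)}$.
\item[(iii)] In case (ii), suppose that $\Gamma$ has a cycle of length at least $1000$. Let $\varpi\ge0$, and insert in the integrand the factor $\varpi(\sum\pm|x_e|)$, where the sum runs over the cycle and the signs are arbitrary. Then the bound in (ii) holds with an additional factor $m\|\varpi\|_{L^1}$.
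\end{enumerate}
\end{lemma}

\begin{proof}
Rescale to $m=1$. By connectedness, the exponential factors are at most $e^{-d/4}$, where $d$ is the diameter of the configuration. We keep this as a weight. For a forest $F$ and exponents $\beta_e\le3$,
\begin{equation}\label{eq:forest}
\int e^{-d/4}\prod_{e\in F}(|x_e|+m/N)^{-\beta_e}\lesssim\ell^{\#\{e:\beta_e=3\}}.
\end{equation}
In case (i), the partition theorem splits $\Gamma$ into three forests. H\"older's inequality and \eqref{eq:forest} give the claim.

For (ii), contract all triple edges. They are disjoint, and each becomes a vertex of degree at most $2$. The resulting graph $\Gamma'$ has multiplicities at most $2$. In $\Gamma'$, two vertices span at most $2$ edges, three span at most $5$, and any set $S$ spans at most $2|S|$. Hence every edge set $\mathcal A$ satisfies $|\mathcal A|\le\frac83r(\mathcal A)$, where $r$ is the rank in the graphic matroid.

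Replace each edge of $\Gamma'$ by $40$ copies. Since $40\cdot\frac83<107$, we can split the copies into $117$ forests $F_i$. Add to each $F_i$ one edge for every contracted pair, which yields a forest in $\Gamma$. H\"older's inequality with $117$ equal factors gives integrals \eqref{eq:forest}. The exponent is $3$ on contracted pairs and $117/40<3$ on all other edges. This proves (ii).

For (iii), note that a triple edge meeting the cycle joins two consecutive vertices of it. So the cycle descends to a cycle of length at least $500$ in $\Gamma'$. On it, choose $117$ disjoint triples $(a_i,v_i,b_i)$ of consecutive vertices. Define the $i$-th matroid by calling $F$ independent if no edge of $F$ meets $v_i$, and $F$ together with a new edge $a_ib_i$ is a forest. Its rank satisfies $r_i\ge r-5$, and $r_i(\mathcal A)=r(\mathcal A)$ unless $\mathcal A$ meets $a_i$ or $v_i$. As $\mathcal A$ meets at most $2r(\mathcal A)$ vertices, $\sum_ir_i(\mathcal A)\ge107\,r(\mathcal A)$. We may therefore choose $F_i$ independent in the $i$-th matroid.

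Apply H\"older's inequality with $\varpi$ included in the weight. In the $i$-th factor, the vertex or pair $v_i$ is a component of the forest. Translating it changes only two terms in the argument of $\varpi$. In bipolar coordinates $r_1=|y-x|$ and $r_2=|y-x'|$, we have $dy=2\pi r_1r_2\,dr_1dr_2/|x-x'|$. Hence
\[
\int e^{-c(r_1+r_2)}\varpi(\pm r_1\pm r_2+c')\,dy\lesssim\frac{\|\varpi\|_{L^1}}{|x-x'|}.
\]
On the torus we apply this to the finitely many relevant lifts of $x$ and $x'$. Here $x$ and $x'$ are the two neighbors of $v_i$ on the cycle, one of them shifted by the internal displacement of $v_i$ if it is a pair. They lie in different components of the forest. So $|x-x'|^{-1}$ can be integrated by translating one of these components. What remains is \eqref{eq:forest}.
\end{proof}

\subsection{Picard iterates}
Let $B$ be $\BB_2$ or $\BB_4$. A deterministic \emph{background} $\bar u$ is \emph{admissible} if, on the unit neighborhood of $B$,
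\[
|\cos(t|\nabla|)\bar u|\le m^{15/16}\quad(|t|\le1/m),\qquad\|\bar u\|_{C^{1/3}}\le m^2 .
\]
Let $Z$ be the stationary solution of $dZ=-Z\,ds+\sqrt2\Lambda^{-1}d\mathsf W$, where $\mathsf W$ is a cylindrical Wiener process. Let $p$ be an independent white noise.

Solve the equation
\[
u(s)=\bar u+Z(s)-\alpha\int_{-\infty}^se^{s'-s}\Lambda^{-2}\Rc^*\big(\one_BP(\Rc u(s'))\big)\,ds'
\]
as a formal power series in $\alpha$. Let $u_0=\bar u+Z+Y$ be the sum of the terms of order at most $n$, and let $\varphi_0=\Rc u_0$. Let $\mathsf E$ be the part of $\alpha\one_BP(\varphi_0)$ of order greater than $n$.

Similarly, for $R\le\ell$, solve $\Box u+\alpha\rho_N*(\one_{B_R}P(\rho_N*u))=0$ formally for $0\le t\le1/m$. The initial position is the above series at $s=0$, and the initial velocity is $p$. Let $\tilde u_0$ be the sum up to order $n$, and put $\tilde\varphi=\rho_N*\tilde u_0$ and $I=[0,1/m]\times B_R$. Let $\tilde{\mathsf E}$ be the part of $\alpha\one_IP(\tilde\varphi)$ of order greater than $n$. We now set $\alpha=1$ and $W=\one_IP'(\tilde\varphi)$.

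\begin{lemma}[Estimates for the iterates]\label{lem:picard}
Let $\bar u$ be admissible. For all $q<\infty$,
\begin{equation}\label{eq:S0}
\|Y(s,x)\|_{L^q(\mathbb P)}\lesssim m^{13/16},\qquad\big\|\|\Lambda^{-1}\Rc^*\mathsf E(s)\|_{L^2}\big\|_{L^q(\mathbb P)}\lesssim m^{7-n/8}.
\end{equation}
On an $m$-certain event, the following hold for all $s\in[-\ell^2,0]$ and all $g$:
\begin{equation}\label{eq:S}
\begin{gathered}
\|\varphi_0\|_{L^\infty(B)}\le N^{9/16},\qquad
|\la\one_B\varphi_0,g\ra|\le m^{-1/20}\int(m|g|+|\nabla g|),\\
\|\Lambda^{-1}\Rc^*\one_BP'(\varphi_0)\Rc\Lambda^{-1}\|_{L^2\to L^2}\le m^{-1/20}.
\end{gathered}
\end{equation}
If $m\ge\ell^{4/5}$, then on an $m$-certain event, for $1\le k\le40$,
\begin{equation}\label{eq:W}
\begin{gathered}
\|\tilde\varphi\|_{L^\infty(I)}\le N^{9/16},\qquad
\Big|\int_I\tilde\varphi\,\psi_1\psi_2\psi_3\Big|\le m^C\prod_{i=1}^3\|\psi_i\|_X,\\
\|\tilde{\mathsf E}\|_{X'}\le m^{10-n/8},\qquad
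\|W(\G W)^{k-1}\|_{X\to X'}\le m^{3-k/8}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction to graphs.} At each point, the Gaussian part of $\varphi_0$ or $\tilde\varphi$ has variance $c_\rho N(x)+O(m)$. Wick ordering with respect to this variance gives
\[
P(\varphi)=\lambda\wick{\varphi^3}+M'\varphi,\qquad P'(\varphi)=3\lambda\wick{\varphi^2}+M',\qquad|M'|\lesssim m+\ell .
\]
A term of order $k$ is thus a sum over trees with $k$ vertices. Each vertex is quartic, or is quadratic with coefficient $M'$. Each leaf is Gaussian or is a background leg.

By Wick's theorem, moments are sums over pairings of the Gaussian leaves, and no self-loops occur. The resulting covariance edges are $O(K)$ uniformly in all times. We integrate the time of each vertex against the edge to its parent, starting from the leaves. By the kernel estimates, each tree edge then becomes $O(K)$ as well. Each background leg is bounded by $m^{15/16}$.

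\emph{Step 2: Counting.} Consider two trees whose roots are joined by one further edge, or trees attached to a cycle. Suppose there are $V_4$ quartic vertices, $V_2$ quadratic vertices, and $b$ background legs. Put $V=V_4+V_2$ and $t=t(\Gamma)$. Counting half-edges gives $2E+b=4V_4+2V_2$.

At least $V-1$ edges are not covariance edges, so the number of covariance edges is at most $V_4+1-b/2$. Each triple edge contains at least two of them. Hence $b\le2V_4+2-4t$. Since $|B|\lesssim m^9$ and $\ell\le m^{3/2}$, Lemma \ref{lem:graph}(ii) bounds the diagram by
\begin{equation}\label{eq:count}
|B|\,m^{3}\,m^{-V_4+7b/16}\Big(\frac{m+\ell}{m^2}\Big)^{V_2}\ell^t\lesssim m^{13}\,m^{-V/8}\,(\ell m^{-7/4})^t\lesssim m^{13-V/8}.
\end{equation}
If instead the two roots are attached to a fixed external point, the same count gives $m^{15/8-V/8}$, where $V\ge2$.

With hypercontractivity, this proves \eqref{eq:S0}. It also bounds the terms of positive order in $\tilde\varphi$ by $m^{13/16}$ in $L^q(\mathbb P)$. For $\|\tilde{\mathsf E}\|_{X'}^2$, the joining edge is $\Dc$. By \eqref{eq:cone}, its time integral is $O(\ell^2K)$, and the bound in \eqref{eq:W} follows.

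\emph{Step 3: Operators.} The trace of the $2q$-th power of the operator in \eqref{eq:S} is a sum of diagrams with a cycle of length $2q$. Its expectation is $O(m^{13-q/4})$. For large $q$, the $L^{2q}(\mathbb P)$-norm of its Schatten $2q$-norm is therefore $O(m^{-1/10})$.

Let $\mathcal T=W(\G W)^{k-1}$. Then
\[
\|\mathcal T\|_{X\to X'}^{2q}\le\tr\big((\mathcal T\Dc\mathcal T^*\Dc)^q\big).
\]
The diagrams on the right have a cycle of $2qk$ edges obeying \eqref{eq:cone}, of which $2q$ are $\Dc$. Integrate out the times in the attached trees as in Step 1. Integrating the times on the cycle then leaves a sum over signs of $\varpi_*(\sum\pm|x_e|)$. Here $\varpi_*$ is the convolution of the functions $\varpi$, so $\|\varpi_*\|_{L^1}\lesssim\ell^{4q}\le m^{5q}$. By Lemma \ref{lem:graph}(iii) and \eqref{eq:count}, the expected trace is $O(m^{14+5q-qk/4})$. Markov's inequality with large $q$ gives the last bound in \eqref{eq:W}.

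\emph{Step 4: Suprema.} In a static diagram, the integrals over the times $s$ factor off from the spatial integrals, and they are Lipschitz in the times of the roots. So the moment bounds above hold for increments from $s$ to $s'$, with an extra factor $|s-s'|$. All moments of a Banach-valued Gaussian polynomial of bounded degree are comparable. Kolmogorov's criterion therefore makes the bounds uniform in $s\in[-\ell^2,0]$, at a loss of an arbitrarily small power of $m$.

The fields $\varphi_0$ and $\tilde\varphi$ have pointwise moments $O(N^{1/2})$, and their derivatives in $x$ and $t$ have moments $N^{O(1)}$. This gives the two $L^\infty$-bounds.

\emph{Step 5: The remaining bounds.} The Gaussian parts $\one_B\Rc Z$ and $\one_Iz$, where $z$ is the Gaussian part of $\tilde\varphi$, have covariance $O(K)$. Their Littlewood--Paley pieces at frequency $k$ thus have variance $O(k)$. Standard Gaussian estimates give, on an $m$-certain event,
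\[
\|P_k(\one_B\Rc Z)\|_\infty\le k^{1/2}(km)^{1/100},\qquad\|P_k(\one_Iz)\|_\infty\le\ell k^{1/2}.
\]
The second bound in \eqref{eq:S} follows if $m\Lambda^{-2}(\one_B\varphi_0)$ and $\nabla\Lambda^{-2}(\one_B\varphi_0)$ are at most $m^{-1/20}$ in $L^\infty$. For $Z$, sum the first estimate above. For $\bar u$, use admissibility. For $Y$, use \eqref{eq:S0} and Young's inequality in $L^q_x$ with large $q$.

In the trilinear bound of \eqref{eq:W}, we have $\|\tilde\varphi-z\|_{L^4(I)}\le m^C$, so this part follows from \eqref{eq:strichartz}. When $P_k(\one_Iz)$ is paired with $\psi_1\psi_2\psi_3$, one factor has frequency $\gtrsim k$. Put that factor in $L^2$ and the other two in $L^4$. By \eqref{eq:strichartz}, the sum over $k$ costs a power of $\ell$.
\end{proof}

\section{Gaussian representation of the Gibbs measure}\label{sec:rep}

For $\kappa\in\{0,1\}$, consider
\begin{equation}\label{eq:SQ}
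du=-(u-\bar u)\,ds-\Lambda^{-2}\big(\Rc^*f(\Rc u)-\kappa m^2u\big)\,ds+\sqrt2\Lambda^{-1}d\mathsf W .
\end{equation}
This is a Langevin equation with Lipschitz drift. If $\kappa=1$ and $\bar u=0$, it preserves $\nu_\ell$. If $\kappa=0$, it preserves the probability measure proportional to $e^{-U}\mathcal N(\bar u,\Lambda^{-2})$. Let $u$ be the corresponding two-sided stationary solution. Construct $u_0$ from the same noise, and put $w=u-u_0$. The mild form of \eqref{eq:SQ} shows that $w(s)\in H^1$.

\subsection{The energy estimate}
Fix a small constant $\eta_0>0$. For $x_0\in\T$, let $\omega$ be the periodization of $\exp(-\eta_0\la m(x-x_0)\ra)$, and define
\[
\|w\|_\omega^2=\int\omega\,(|\nabla w|^2+m^2w^2).
\]
Let $\Omega(s)=\T\setminus B$ if \eqref{eq:S} holds at time $s$, and let $\Omega(s)=\T$ otherwise.

\begin{lemma}[Energy estimate]\label{lem:energy}
We have $\|w(0)\|_\omega^2\lesssim\int_{-\infty}^0e^s\mathcal Y(s)\,ds$, where
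\[
\mathcal Y=\|\Lambda^{-1}\Rc^*\mathsf E\|_{L^2}^2+\kappa\big(m+m^4\|\Lambda^{-2}u_0\|_\omega^2\big)+\int_\Omega\omega\,(N(x)+|\varphi_0|)^6 .
\]
\end{lemma}

\begin{proof}
Put $\psi=\Rc w$ and $F=f(\varphi_0+\psi)-\one_BP(\varphi_0)$. Then
\[
\partial_sw=-w-\Lambda^{-2}\big(\Rc^*(F+\mathsf E)-\kappa m^2(w+u_0)\big).
\]
We have $\Lambda^{-2}(m^2\omega-\nabla\cdot\omega\nabla)w=\omega\tilde w$, where
\[
\tilde w=w+\Kc w,\qquad\Kc w=\omega^{-1}\Lambda^{-2}\nabla\cdot(w\nabla\omega).
\]
Define $\tilde\psi$ by $\omega\tilde\psi=\Rc(\omega\tilde w)$. It follows that
\begin{equation}\label{eq:energy}
\tfrac12\partial_s\|w\|_\omega^2+\|w\|_\omega^2+\int\omega F\tilde\psi=-\la\Rc^*\mathsf E,\omega\tilde w\ra+\kappa m^2\la w+u_0,\omega\tilde w\ra .
\end{equation}

The kernel of $\Kc$ is $O(\eta_0me^{-m|x-y|/2}|x-y|^{-2})$, which has mass $O(\eta_0)$. Moreover, $\|\tilde w\|_\omega+\|\psi\|_\omega+\|\tilde\psi\|_\omega\lesssim\|w\|_\omega$. Poincar\'e's inequality at scale $1/N(x)$ gives
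\begin{equation}\label{eq:poincare}
\int\omega N(x)^2\big(|w-\psi|^2+|\tilde\psi-\psi-\Kc\psi|^2\big)\lesssim\|w\|_\omega^2 .
\end{equation}
Let $\Theta(r)=\min(r^4,N(x)^{5/4}r^2)$. It is comparable to a convex function of $r$, and it changes by at most $e^{2|x-y|}$ between $x$ and $y$. Jensen's inequality and \eqref{eq:poincare} yield
\begin{equation}\label{eq:theta}
\int\omega\,\Theta(\tilde\psi-\psi)\lesssim\eta_0^2\int\omega\,\Theta(\psi)+N^{-1/2}\|w\|_\omega^2 .
\end{equation}

Let $\psi^\flat$ be $\psi$ truncated to $[-\frac12N^{5/8},\frac12N^{5/8}]$. We decompose
\[
F=\begin{cases}
g+P'(\varphi_0)\psi+3\lambda\varphi_0\psi\psi^\flat&\text{on }\T\setminus\Omega,\\
g+O\big(N(x)|\psi|+(N(x)+|\varphi_0|)^3\big)&\text{on }\Omega,
\end{cases}
\]
where $g=\lambda\Vc_x'(\psi)$ on $\Omega$. We claim that $g\psi\sim\Theta(\psi)$ everywhere. This is clear on $\Omega$. Off $\Omega$, we have $g=\lambda\psi^3$ if $\psi=\psi^\flat$. Otherwise $g/\psi\sim N^{5/4}$, because $|\varphi_0|\le N^{9/16}$.

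We have Young's inequality $|r'|\Theta(r)/|r|\le\delta\Theta(r)+C_\delta\Theta(r')$. Together with \eqref{eq:theta}, for small $\eta_0$, it gives
\[
\int\omega g\tilde\psi\ge c\int\omega\,\Theta(\psi)-O(N^{-1/2})\|w\|^2_\omega .
\]
We now absorb the other terms.

The operator $\Rc^*\one_BP'(\varphi_0)\Rc$ has range $O(1/N)$. A partition of unity at scale $1/m$ and \eqref{eq:S} thus bound the term containing $P'(\varphi_0)$ by $O(m^{-1/20})\|w\|_\omega^2$.

Again by \eqref{eq:S}, the term containing $\varphi_0\psi\psi^\flat$ is at most a constant times
\[
m^{-1/20}\int\omega\big(|\psi\psi^\flat|(m|\tilde\psi|+|\nabla\tilde\psi|)+|\psi^\flat\tilde\psi||\nabla\psi|\big)
\lesssim m^{-1/20}\Big(\|w\|_\omega^2+\int\omega\,\Theta(\psi)\Big).
\]
Here we used $(\psi\psi^\flat)^2\le\Theta(\psi)$, $(\psi^\flat\tilde\psi)^2\le\Theta(\psi)+\Theta(\tilde\psi)$, and \eqref{eq:theta}.

For the error on $\Omega$, use $N(x)r^2\le\delta\Theta(r)+C_\delta N(x)^2$ and Cauchy--Schwarz. Similarly, $m^2r^2\le\delta\Theta(r)+C_\delta m^4$ and \eqref{eq:poincare} absorb $m^2\la w,\omega\tilde w\ra$, up to an error $O(m^4\int\omega)=O(m)$. The terms containing $\mathsf E$ and $u_0$ are treated by Cauchy--Schwarz.

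Thus \eqref{eq:energy} gives $\partial_s\|w\|_\omega^2+\|w\|_\omega^2\lesssim\mathcal Y$. Integrate from $-\infty$, using stationarity.
\end{proof}

Apply the same argument with $\kappa=1$, $\bar u=0$, $u_0=Z$, $\mathsf E=0$, and $B=\varnothing$. It gives the crude bound
\begin{equation}\label{eq:crudemoment}
\big\|\|u-Z\|_\omega\big\|_{L^q(\mathbb P)}\lesssim_qN(x_0)^C\qquad\text{for all }x_0\in\T,\ q<\infty .
\end{equation}

\subsection{The coupling}

\begin{proposition}[Gaussian representation]\label{prop:rep}
Let $\ell^{4/5}\le m\le N^{1/10}$ and $B=\BB_2$. There is a coupling of $u\sim\nu_\ell$, a random background $\bar u$, and a process $Z$ independent of $\bar u$, such that on an $m$-certain event $\bar u$ is admissible and
\[
\|u-u_0(0)\|_{H^1(\BB_1)}\le m^{-A}.
\]
\end{proposition}

\begin{proof}
Let $\xi$ be a white noise independent of $u$, and put $\mathsf y=u+\xi/m$ and $\bar u=m^2\Lambda^{-2}\mathsf y$. Given $\mathsf y$, the law of $u$ is proportional to $e^{-U}\mathcal N(\bar u,\Lambda^{-2})$.

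\emph{Step 1: The background is admissible.} Apply Lemma \ref{lem:energy} with mass $m_1=m^{5/6}\ge\ell^{2/3}$, with $\kappa=1$, zero background, and $B=\BB_4$. This gives $u=Z_1+Y_1+w_1$. Let $x_0\in\BB_3$.

On the event of Lemma \ref{lem:picard}, the set $\Omega(s)$ is at distance at least $10\ell$ from $x_0$ for $s\in[-\ell^2,0]$. Also $N(x)\lesssim Ne^{|x-x_0|}$, and $\varphi_0(x)$ has moments $N(x)^{O(1)}$. So the last term of $\mathcal Y$ contributes $N^{O(1)}(e^{-c\ell m_1}+e^{-\ell^2})$ in expectation on this event, which is negligible.

By \eqref{eq:S0} and the Gaussian bound for $Z_1$, the term $m_1^4\|\Lambda^{-2}u_0\|_\omega^2$, formed with mass $m_1$, has moments $O(m_1^{5/8})$. Take a union bound over a net of mesh $1/m_1$. On an $m$-certain event we obtain $\|w_1\|_\omega^2\lesssim m_1$ for all $x_0\in\BB_3$. By Sobolev embedding, $w_1$ has $L^6$-norm $O(m_1^{1/2})$ on each ball of radius $1/m$ centered in $\BB_3$.

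For $|t|\le1/m$, the kernel $k_t$ of $m^2\cos(t|\nabla|)\Lambda^{-2}$ is $O(m^2e^{-m|x|}/|x|)$. On the unit neighborhood of $\BB_2$, the contribution from outside $\BB_3$ is negligible by \eqref{eq:crudemoment}. H\"older's inequality gives $|k_t*w_1|\lesssim(mm_1)^{1/2}=m^{11/12}$. By \eqref{eq:S0}, $|k_t*Y_1|\le m^{7/8}$. The Gaussian field $k_t*(Z_1+\xi/m)$ has variance $O(m)$, and it is H\"older continuous of every order below $1/2$ on the scale $1/m$. It is therefore $m$-certainly at most $m^{3/4}$. The same estimates, applied to increments of $k_0$, give $\|\bar u\|_{C^{1/3}}\le m^2$.

\emph{Step 2: The conditional measure.} Given $\mathsf y$, run the stationary solution of \eqref{eq:SQ} with $\kappa=0$. At time zero, its unconditional law is $\nu_\ell$. When $\bar u$ is admissible, apply Lemmas \ref{lem:picard} and \ref{lem:energy} with $B=\BB_2$ and $x_0\in\BB_1$.

By \eqref{eq:crudemoment}, $\Rc\bar u(x)$ has moments $N(x)^{O(1)}$. So the last term of $\mathcal Y$ is again negligible. The first term is $O(m^{14-n/4})$ by \eqref{eq:S0}. Take $n$ large and sum over a net of points $x_0$.
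\end{proof}

\section{Proof of main estimates}\label{sec:proofs}

\subsection{Static estimates}

\begin{proof}[Proof of Proposition \ref{prop:static}]
For each $\ell^{4/5}\le m\le N^{1/10}$, write $u=\bar u+Z+Y+w$ as in Proposition \ref{prop:rep}. Then $m$-certainly $\|u\|_{H^{-1/2-\epsilon}(B)}\le m^2$ on a given unit ball $B\subseteq\BB_1$. Letting $m$ vary, and using \eqref{eq:crudemoment} for the remaining tail, gives the moment bound. The $L^\infty$-bound follows from the case $m=N^{1/10}$, from \eqref{eq:S}, and from $\|\Rc w\|_\infty\lesssim N^{1/2}\|w\|_{H^1}$.

For $e=(e_0,e_1)$, the time derivative is $\la p,e_0\ra-\la\nabla_uH,e_1\ra$. Integration by parts gives
\[
\E\la\nabla_uH,e_1\ra^2=\|\nabla e_1\|_{L^2}^2+\E\int f'(\Rc u)(\Rc e_1)^2 .
\]
With $\psi=\Rc w$, we have $m$-certainly $f'(\Rc u)=P'(\varphi_0)+6\lambda\varphi_0\psi+3\lambda\psi^2$ on $B_2$. By \eqref{eq:S}, the last integral is then $O(m^2)$. It is always $O(N^{5/4})$. Letting $m$ vary shows that its expectation is $O(\ell^2)$.
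\end{proof}

\subsection{Transport}

\begin{proof}[Proof of Proposition \ref{prop:transport}]
We have $\|\Qc^*\|_{L^2\to L^2}\lesssim N^{-2}$ and $\|\Qc^*\|_{L^2\to H^{1/2}}\lesssim N^{-3/2}$. Also $|f'|\lesssim N^{5/4}$ on $\supp\dot\theta$. Thus $\|Dv\|_{L^2\to H^{1/2}}\lesssim N^{-1/4}$, and (i) follows from Gronwall's inequality.

By Proposition \ref{prop:static}, $N$-certainly $\|\Rc u\|_{L^2(\supp\dot\theta)}\le N^{0.61}$ for all parameters between $\ell$ and $\ell'$. By Gronwall's inequality again, along the whole trajectory,
\begin{equation}\label{eq:displace}
N^{-2}\|f(\Rc u)\|_{L^2(\supp\dot\theta)}\lesssim N^{-3/4+0.61}.
\end{equation}
This proves (ii). It remains to prove (iii).

\emph{Step 1: The defect.} Let $h$ be a smooth function with bounded derivatives, and let $\ell'$ be fixed. Differentiating the density and integrating by parts gives
\[
\frac d{d\ell}\E_{\nu_\ell}[h\circ T_{\ell\to\ell'}]=-\operatorname{Cov}_{\nu_\ell}(h\circ T_{\ell\to\ell'},r),\qquad r=\partial_\ell U+\la\nabla_uH,v_\ell\ra-\tr Dv_\ell .
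\]
It suffices to show that $\E|r-c|\lesssim N^{-1/8}$ for a constant $c=c(\ell,L)$.

Since $\partial_\ell\Rc=\Qc(-\Delta)$, the term $\la f,\partial_\ell\Rc u\ra$ in $\partial_\ell U$ cancels $\la-\Delta u,v_\ell\ra$. Next,
\[
-\tr Dv_\ell=\int f'(\Rc u)\,(\Rc\Qc^*)(x,x)\,dx,\qquad(\Rc\Qc^*)(x,x)=\tfrac12c_\rho\dot\theta N(x).
\]
Where $f=P$, this cancels the derivative of the Wick counterterm up to a constant. Put $\dot C=\Rc\Qc^*+\Qc\Rc^*$ and $\dot\gamma=\frac{3\lambda^2}{8\pi^2}\dot\theta$. If $\varphi=\Rc u$ satisfies $|\varphi|\le N^{5/8}$ on $\BB_1$, then up to a constant, $r$ equals
\[
\mathfrak r(\varphi)=\frac12\int\dot\gamma\varphi^2-\frac12\la P(\varphi),\dot CP(\varphi)\ra .
\]

Apply Proposition \ref{prop:rep} with $m=N^\delta$, where $\delta$ is a small absolute constant. By \eqref{eq:crudemoment}, $\|r\|_{L^2}\le N^C$, so the exceptional event is negligible. On the good event, $|\mathfrak r(\varphi)-\mathfrak r(\varphi_0)|\le1/N$. It remains to prove, for each admissible background, that
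\begin{equation}\label{eq:stein}
\E|\mathfrak r(\varphi_0)-c|^2\lesssim N^{-1/4},
\end{equation}
with $c$ independent of the background.

\emph{Step 2: The cancellation.} Let $C_m=\Rc\Lambda^{-2}\Rc^*$ and $\Sigma(x,y)=18\lambda^2\dot C(x,y)C_m(x,y)^2$. We have
\[
|\dot C(x,y)|\lesssim N\one_{|x-y|\le2/N}\lesssim\min\big(K,N^{-1}K^2\big)(x-y),\qquad\int|\Sigma(x,y)|\,dy\lesssim1 .
\]
Let $C_0=\rho_N*\rho_N*(4\pi|\cdot|)^{-1}$ on $\R^3$. By scaling, $\partial_\ell\int_{|y|<1}C_0^3\,dy=1/(16\pi^2)$. For $|x-y|\le2/N$, the kernel $C_m$ differs by $O(m)$ from $C_0$ evaluated at the cutoff $N(x)$. Since $\theta_\ell$ and $\dot\theta$ are Lipschitz, we conclude that
\[
\int\Sigma(x,y)\,dy=\dot\gamma(x)+O(m/N).
\]
Expand $P(\varphi_0(x))P(\varphi_0(y))$ in Wick products. Up to a constant, $\mathfrak r(\varphi_0)=\mathrm I+\mathrm{II}+\mathrm{III}$. Here $\mathrm I$ collects the terms with at most one contraction between $x$ and $y$, and
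\begin{align*}
\mathrm{II}&=\frac12\int\Big(\dot\gamma(x)-\int\Sigma(x,y)\,dy\Big)\wick{\varphi_0(x)^2}\,dx,\\
\mathrm{III}&=-\frac12\iint\Sigma(x,y)\,\wick{\varphi_0(x)(\varphi_0(y)-\varphi_0(x))}\,dx\,dy .
\end{align*}

\emph{Step 3: The diagrams.} The mean and the variance of each term are sums of connected diagrams. We extract a small factor from each diagram once. In the variance, we do this in only one of the two copies.

In $\mathrm{II}$, the coefficient is $O(m/N)$. In $\mathrm I$, we bound $\dot C$ by $N^{-1}K^2$. This gives a factor $1/N$ and doubles an edge. In $\mathrm{III}$, we have $|x-y|\le2/N$, so $x$ and $y$ may be treated as one vertex of degree two. If the difference falls on an edge, the gradient bound gives a factor $1/N$ and doubles that edge. If it falls on a background leg, admissibility gives a factor $m^2N^{-1/3}$.

Each resulting graph arises from a connected graph with degrees at most $4$ by doubling at most one edge. Its multiplicities are at most $3$. For the two vertices of $\mathrm I$, this holds because they have at most one contraction. For all other pairs, it follows from connectedness and the degrees. A vertex set $S$ spans at most $2|S|+1$ edges. Equality can hold only if $S$ is the whole graph and there is no background leg.

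Hence Lemma \ref{lem:graph}(i) applies to every graph except those with three vertices and seven edges. These exceptions occur only in the mean of $\mathrm I$. They do not involve $\bar u$, and we include them in $c$. For all other graphs, the count \eqref{eq:count}, used with $t=0$, gives the bound $N^{-1/3}m^C\ell^{O(1)}$. For small $\delta$, this proves \eqref{eq:stein}.
\end{proof}

\subsection{The linearized flow}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $R=j+5$.

\emph{Step 1: The flow $S^R$.} We claim that for $\phi$ in an $m$-certain set,
\begin{equation}\label{eq:SR}
\|DS^R_t(\phi')\|_{\Hc\to\Hc}\le m^C\quad\text{if }\|\phi'-\phi\|_{\Hc(B_{R+1})}\le m^{-C}\text{ and }|t|\le1/m .
\end{equation}
By time reversal, we may assume $t\ge0$. We work on the event where Proposition \ref{prop:rep} and \eqref{eq:W} hold.

By \eqref{eq:G} and \eqref{eq:W}, $\|(\G W)^k\|_{X\to X}\lesssim m^{4-k/8}$ for $k\le40$. Hence
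\[
\|(1+\G W)^{-1}\|_{X\to X}\lesssim m^4 .
\]
Since $|\tilde\varphi|\le N^{9/16}$ on $I$, we have there, for all real $\psi$,
\[
f'(\tilde\varphi+\psi)=P'(\tilde\varphi)+6\lambda\tilde\varphi\psi+O(\psi^2).
\]
Indeed, for $|\psi|\le\frac12N^{5/8}$ this is Taylor's formula, and for larger $|\psi|$ all terms are $O(\psi^2)$. By \eqref{eq:W} and \eqref{eq:strichartz}, there is an absolute $C_1$ with
\begin{equation}\label{eq:perturb}
\|\one_If'(\tilde\varphi+\psi)-W\|_{X\to X'}\le m^{C_1}\big(\|\psi\|_X+\|\psi\|_X^2\big).
\end{equation}

Let $u$ solve \eqref{eq:loc} with data $\phi'$. On $I$, the function $\psi=\rho_N*(u-\tilde u_0)$ solves
\[
(1+\G W)\psi=\psi_{\rm lin}-\G\tilde{\mathsf E}-\G\big(\one_I(f(\tilde\varphi+\psi)-f(\tilde\varphi))-W\psi\big).
\]
Here $\psi_{\rm lin}$ is the mollified free wave, cut off in time, whose data extend $(\phi'-\tilde u_0[0])|_{B_{R+1}}$. By Proposition \ref{prop:rep} and \eqref{eq:G}, $\|\psi_{\rm lin}\|_X\lesssim m^{1-C}$. Take $C$, and then $n$, large. By \eqref{eq:perturb}, the equation is solved by contraction in the ball of radius $m^{-C_1-5}$ in $X$. Uniqueness for \eqref{eq:loc} identifies the solution on $I$.

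Consequently, with $V=\one_If'(\rho_N*u)$, we have $\|V\|_{X\to X'}\lesssim m^3$ and $\|(1+\G V)^{-1}\|_{X\to X}\lesssim m^4$. Let $w$ solve the linearized equation. Then $\rho_N*w$ agrees on $[0,1/m]$ with a function of $X$-norm $O(m^5\|w[0]\|_\Hc)$. So $F=V\rho_N*w$ satisfies $\|F\|_{X'}\lesssim m^8\|w[0]\|_\Hc$.

To bound $w[t]$, pair Duhamel's formula with a free wave $w'$ of unit norm in $\Hc$. Smooth the indicator of $[0,t]$ at scale $N^{-2}$. The product of the smoothed indicator with $\rho_N*w'$ has $X$-norm $O(m\ell)$. By \eqref{eq:strichartz}, the smoothing error is $O(N^{-2}N^{5/4}\ell m^5\|w[0]\|_\Hc)$. This proves \eqref{eq:SR}.

The map $DS^R_t$ preserves the symplectic form, which identifies $\Hc$ with its dual. Its inverse therefore obeys the same bound. Hence the propagator between any two times in $[-1/m,1/m]$ has norm at most $m^{2C}$.

\emph{Step 2: Passage to $S$.} Choose a compact $m$-certain set $\mathcal G$ on which \eqref{eq:SR} holds and $\|\phi\|_{\X(B_{\ell+2})}\le N$. Let $\phi'$ be as in the proposition. Then $\|\phi'\|_{\X(B_{\ell+2})}\lesssim N+\varepsilon_{j+8}^{-1}$. So the force along $S_t\phi'$ is at most $e^{N^{3/4}}$ in $L^2(B_\ell)$.

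By Lemma \ref{lem:speed}, the mollified fields of $S_t\phi'$ and $S_t^R\phi'$ differ by at most $e^{-N^{5/6}}$ on $B_{j+4}$. The two linearized potentials thus differ there by $O(N^{5/8}e^{-N^{5/6}})$.

Let $w^R$ solve the linearized equation along $S^R_t\phi'$, with data at time $t'$ given by a norm-minimizing extension of $w[t']|_{B_{j+8}}$. Applying Lemma \ref{lem:speed} to $w-w^R$ gives
\[
\|w[t]\|_{\Hc(B_j)}\le m^{2C}\|w[t']\|_{\Hc(B_{j+8})}+e^{-N^{4/5}}\|w[t']\|_{\Hc(B_{\ell+j+8})}.
\]
Since $e^{-N^{4/5}}\le\varepsilon_{j+8}$, the right side is at most $m^{2C}\|w[t']\|_{j+8}$. The second part of $\|w[t]\|_j$ is bounded by Lemma \ref{lem:speed}, because $e^{O(N^{5/8})}\varepsilon_j\le\varepsilon_{j+8}$. Enlarging $C$ completes the proof.
\end{proof}

\appendix
\section{The flow property for sharp truncations}\label{app}

Let $\Xi^N_t$ and $\mu_{\le N}$, for dyadic $N$, be the truncated flows and Gibbs measures of \cite{BDNY} on their phase space $\mathscr H^{-1/2-\epsilon}(\T^3)$. Each $\Xi^N_t$ is continuous and preserves $\mu_{\le N}$, and $\mu_{\le N}$ converges weakly to a measure $\mu$. By \cite[Theorem 1.3]{BDNY}, $\Xi^N_t$ converges $\mu$-almost surely to a map $\Xi_t$ that preserves $\mu$. The proof of that theorem \cite[Subsection 4.3]{BDNY} also shows that, for all $t\in\R$ and $\delta>0$,
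\begin{equation}\label{eq:BDNY}
\lim_{N\to\infty}\sup_{M\ge N}\mu_{\le M}\big(\|\Xi^M_t\phi-\Xi^N_t\phi\|>\delta\big)=0 .
\end{equation}

\begin{proposition}
For all $s,t\in\R$, we have $\Xi_{t+s}=\Xi_t\circ\Xi_s$ $\mu$-almost surely.
\end{proposition}

\begin{proof}
Fix $\delta>0$. Take $K$ large, then $N$ large depending on $K$, and let $M\ge N$. Consider
\[
\Xi^N_{t+s}\phi,\qquad\Xi^M_t\Xi^M_s\phi,\qquad\Xi^K_t\Xi^M_s\phi,\qquad\Xi^K_t\Xi^N_s\phi .
\]
Consecutive terms differ by at most $\delta$ outside a set of $\mu_{\le M}$-measure $\delta$. For the first pair, this is \eqref{eq:BDNY}. For the second, it follows from \eqref{eq:BDNY} and invariance. For the third, it follows from \eqref{eq:BDNY}, the continuity of $\Xi^K_t$, and the tightness of $(\mu_{\le M})$.

The set $\{\|\Xi^N_{t+s}\phi-\Xi^K_t\Xi^N_s\phi\|>3\delta\}$ is open. Letting $M\to\infty$ shows that its $\mu$-measure is at most $3\delta$. Now let $N\to\infty$, and then let $K\to\infty$, using that $\Xi_s$ preserves $\mu$. Since $\delta$ is arbitrary, the claim follows.
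\end{proof}

\end{document}
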